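\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\bfx}{\mathbf{x}}
\newcommand{\bfQ}{\mathbf{Q}}
\newcommand{\bfL}{\mathbf{L}}
\newcommand{\bfF}{\mathbf{F}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\newcommand{\cconv}{\overline{\conv}\,}

\title{The local geometry of convex hulls on manifolds:\\ A conjecture of Lytchak and Petrunin}
\author{Claude}
\date{Autonomous unpublished manuscript}

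\begin{document}
\maketitle

\begin{abstract}
Berger \cite{Ber03} asked whether the convex hull of three points in a Riemannian manifold of dimension at least three is closed. Lytchak and Petrunin \cite{LP22} showed that the answer is negative for generic metrics. They conjectured that a manifold in which all such hulls are compact has constant sectional curvature.

We prove this conjecture for smooth metrics in every dimension, and with any fixed number $N\ge 3$ of points in place of three. For analytic metrics we decide the question for every sufficiently small triple. If the triple spans a totally geodesic triangle, its hull is that triangle. Otherwise, unless the points lie on a geodesic, the hull is not closed and its closure has uncountably many extreme points. This covers complex projective spaces and spaces of positive definite matrices.

Convexity imposes constraints on the Jacobi operator, resembling those that Dai, Gong and Guo \cite{DGG26} obtain from geodesic spheres with a moving center. After an anisotropic blow-up, these constraints become a transport equation for the curvature of the boundary of the hull. This equation is incompatible with convexity near one of the three sides.
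\end{abstract}

\section{Introduction}

The following conventions are in force in all sections.

\begin{enumerate}
\item $\M$ is a connected smooth Riemannian manifold without boundary, of dimension $n\ge 3$. It is analytic only where we say so.

\item The curvature tensor is $\RR(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$. The Jacobi operator of a tangent vector $W$ is $\RR_W:E\mapsto \RR(E,W)W$.

\item Every subset of $\M$ that we consider lies in a small closed ball. Here small means that any two points $p,q$ of the ball are joined by a unique minimizing geodesic, which stays in the ball and depends smoothly on $p,q$. We call it the segment $[p,q]$.

\item Points of $\R^n$ are written $\bfx=(u,z)$, with $u=(x,y)\in\R^2$ and $z\in\R^{n-2}$. The indices $a,b$ range over $\{x,y\}$. For $e,w\in\R^2$ we put $e\wedge w=\det(e,w)$.

\item The letter $C$ denotes a constant that may change from line to line. We pass to subsequences without changing notation.
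\end{enumerate}

\subsection{Convex hulls}

\begin{definition}
A set $\CC\subset\M$ is \underline{convex} if it contains $[p,q]$ whenever it contains $p$ and $q$. A point of $\CC$ is \underline{extreme} if it is not an interior point of a segment in $\CC$. The smallest convex set containing $A$ is denoted by $\conv A$, and its closure by $\cconv A$.
\end{definition}

The set $\cconv A$ is compact and convex. Put $A^{0}=A$, and let $A^{k+1}$ be the union of all segments with endpoints in $A^k$. Then $\conv A=\bigcup_k A^k$. Every point of $\conv A\setminus A$ is therefore interior to a segment in $\conv A$, and
\begin{equation}\label{e:closed}
\conv A\text{ is closed}\ \Longrightarrow\ \text{all extreme points of }\cconv A\text{ lie in }A.
\end{equation}

A manifold of constant curvature has local charts in which geodesics are straight lines, so hulls of small finite sets are compact. Small geodesic triangles on an arbitrary surface are also compact and convex. Berger \cite[Note 6.1.3.1]{Ber03} raised the question of what happens to three points in higher dimensions, and expected compactness to fail for most metrics. Lytchak and Petrunin \cite{LP22} confirmed this for generic metrics, and proposed the following exact form of the statement.

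\begin{conjecture}[Lytchak and Petrunin \cite{LP22}]\label{conj}
If the convex hull of every three-point subset of $\M$ is compact, then $\M$ has constant sectional curvature.
\end{conjecture}

If all these hulls were known to be at most two dimensional, the conclusion would follow from Cartan's classical axiom of planes. The difficulty is to exclude compact convex sets of higher dimension with only three extreme points. The boundary of such a set contains many geodesic segments. A segment in the boundary is not by itself an obstruction: Qiu \cite{Qiu26} recently found, in every manifold of dimension three or four, a convex body whose boundary contains one.

\subsection{Geodesic spheres and Jacobi operators}

Let $\gamma$ be a unit speed geodesic. Identify the tangent spaces along $\gamma$ by parallel transport, and write $R(t)=\RR_{\gamma'(t)}$. Define $n\times n$ matrices $B(s,t)$ and $\sec(s,t)$ by
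\begin{equation}
\partial_t^2B+R(t)B=0,\quad B(s,s)=0,\quad \partial_tB(s,s)=I,\qquad
\sec:=(\partial_tB)B^{-1}.
\end{equation}
For $s<t$, the restriction of $\sec(s,t)$ to $\gamma'(t)^\perp$ is the second fundamental form at $\gamma(t)$ of the sphere centered at $\gamma(s)$. The Taylor expansion of $B$ gives Ledger's formula
\begin{equation}\label{e:ledger}
\sec(s,t)=\frac{I}{t-s}-\frac{t-s}{3}R(s)+O(|t-s|^2).
\end{equation}

\begin{definition}[\cite{LP22}]
The geodesic $\gamma$ is \underline{exceptional} if there is a subspace $V\ni\gamma'$, with $2\le \dim V<n$, that is preserved by every $R(t)$.
\end{definition}

The argument of \cite{LP22} is that a closed hull forces exceptional geodesics to exist, while a generic metric has none. It does not decide the question for metrics that do have them. In a locally symmetric space, for instance, all geodesics are exceptional.

Dai, Gong and Guo \cite{DGG26} met the same condition in their work on oscillatory integrals. They regard $\sec(s,t)$ as a function of the center $s$, and transfer linear relations that hold for all centers to the matrices $R(t)$. On an analytic three dimensional manifold this gives a dichotomy. Either the off-diagonal entry of $R(t)$ vanishes identically in some parallel frame, or it is detected at a finite order and determines the contact order of the distance function; see \cite[Theorem 2.2]{DGG26}. Our Theorem \ref{t:analytic} is a dichotomy in the same spirit, and the two settings are analogous. For a convex set, the linear relations are replaced by inequalities, and the off-diagonal entry is replaced by the block of $\RR$ that maps the plane of a triangle to its normal space.

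\subsection{Invariant planes}

\begin{definition}
A two-plane $\sigma\subset T_p\M$ is \underline{invariant} if $\RR(X,Y)Z\in\sigma$ for all $X,Y,Z\in\sigma$. It is \underline{geodesic} if the surface $\exp_p(\sigma)$ is totally geodesic near $p$.
\end{definition}

Geodesic planes are invariant. In a symmetric space the converse holds, by Cartan's description of totally geodesic submanifolds through Lie triple systems \cite[Chapter IV, Theorem 7.2]{Hel78}.

\section{Statement of main results}

\begin{theorem}\label{t:main}
Fix $N\ge3$. The following are equivalent.
\begin{enumerate}
\item[(1)] $\M$ has constant sectional curvature.
\item[(2)] Every point has a neighborhood $U$ such that $\conv\{q_1,\dots,q_N\}$ is compact for all $q_1,\dots,q_N\in U$.
\item[(3)] Every point has a neighborhood $U$ such that $\conv\{q_1,\dots,q_N\}$ is compact for a dense set of $(q_1,\dots,q_N)\in U^N$.
\end{enumerate}
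In particular, Conjecture \ref{conj} is true.
\end{theorem}

For analytic metrics we can say exactly which small triples have a closed hull. No assumption is made on the angles of the triangle.

\begin{theorem}\label{t:analytic}
Let $\M$ be analytic. Every point of $\M$ has a neighborhood $U$ with the following property. Let $p,q,r\in U$, and suppose that $\exp_p^{-1}q$ and $\exp_p^{-1}r$ span a two-plane $\sigma$. Then the following are equivalent.
\begin{enumerate}
\item[(1)] $\conv\{p,q,r\}$ is closed.
\item[(2)] $\cconv\{p,q,r\}$ has at most countably many extreme points.
\item[(3)] The plane $\sigma$ is geodesic.
\item[(4)] $\conv\{p,q,r\}$ is the union of the segments $[p,q']$ with $q'\in[q,r]$.
\end{enumerate}
\end{theorem}

If item (3) holds, all three sides are exceptional. So a single non-exceptional side prevents the hull from being closed. In dimension three, by \cite[Theorem 2.2]{DGG26}, it is enough that the chaotic curvature condition of some finite order holds along one side.

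Theorem \ref{t:analytic} is explicit in symmetric spaces.

\begin{corollary}\label{c:symmetric}
Let $\M$ be a symmetric space. There is $\epsilon_0>0$ such that, for $p,q,r,\sigma$ as above with mutual distances less than $\epsilon_0$, the hull $\conv\{p,q,r\}$ is closed if and only if $\sigma$ is invariant. In particular:
\begin{enumerate}
\item[(1)] In $\mathbb{CP}^m$ and $\mathbb{CH}^m$, $m\ge2$, the hull is closed if and only if $\sigma$ is complex or totally real.
\item[(2)] Consider the positive definite real $d\times d$ matrices, $d\ge2$, with the affine-invariant metric. For small linearly independent symmetric matrices $X,Y$, the hull of $I,e^X,e^Y$ is closed if and only if $[[X,Y],X]$ and $[[X,Y],Y]$ are linear combinations of $X$ and $Y$.
\end{enumerate}
\end{corollary}

For example, the hull in item (2) is not closed for
\begin{equation}
X=\begin{bmatrix}\epsilon&0\\0&0\end{bmatrix},\qquad
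Y=\begin{bmatrix}0&\epsilon\\ \epsilon&0\end{bmatrix}
\end{equation}
and small $\epsilon>0$, because $[[X,Y],Y]=2\epsilon^3\operatorname{diag}(1,-1)$.

Theorem \ref{t:main} is deduced from the next criterion, which needs no analyticity.

\begin{theorem}\label{t:smooth}
Let $p\in\M$, $N\ge3$ and $v_1,\dots,v_N\in T_p\M$. Suppose that $v_1,v_2,v_3$ are the vertices of a non-degenerate triangle which contains no other $v_i$ and which is a face of the Euclidean polytope spanned by $v_1,\dots,v_N$ (for $N=3$, the polytope itself). Suppose that the plane spanned by $v_2-v_1$ and $v_3-v_1$ is not invariant.

Then there is $\epsilon_0>0$ such that, whenever $0<\epsilon<\epsilon_0$ and $|v_i'-v_i|<\epsilon_0$ for all $i$, the set
\begin{equation}
\conv\{\exp_p(\epsilon v_1'),\dots,\exp_p(\epsilon v_N')\}
\end{equation}
is not closed, and its closure has uncountably many extreme points.
\end{theorem}

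\begin{corollary}\label{c:random}
Suppose that the sectional curvatures at $p$ are not all equal. Choose $N\ge3$ points independently and uniformly in the ball of radius $\epsilon$ about $p$. The outer probability that their convex hull is closed tends to zero as $\epsilon\to0$.
\end{corollary}

Let us describe the proofs. We rescale the triangle to unit size, and magnify the normal directions until the second fundamental form of $\exp_p(\sigma)$ also has unit size. The limit is an affine connection whose Jacobi operators consist of an off-diagonal block only. This block is encoded by a one-form $L$ on the triangle. If the hull has few extreme points, its boundary is flat in the direction $\ker L$.

There is no contradiction yet, since a one-form on a plane always has a kernel. We obtain one by following the remaining curvature $m\ge0$ of the boundary along $\ker L$. It solves a transport equation whose source is a component of $L$, and it vanishes on the sides of the triangle, because they are geodesics. We then find a side at which the source has the wrong sign.

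The results are local. We do not classify large triples, and we do not know whether Theorem \ref{t:analytic} holds for all smooth metrics.

\section{Proof of corollaries}

\subsection{Proof of Corollary \ref{c:symmetric}}

A symmetric space is analytic and homogeneous, and its invariant planes are exactly its geodesic planes. So the first statement follows from Theorem \ref{t:analytic}.

In $\mathbb{CP}^m$ and $\mathbb{CH}^m$, with complex structure $J$, the vector $\RR(X,Y)Y$ is a non-zero multiple of $X+3\langle X,JY\rangle JY$ for orthonormal $X,Y$. It lies in $\sigma=\operatorname{span}\{X,Y\}$ exactly when $\langle X,JY\rangle=0$ or $JY\in\sigma$. These conditions are symmetric in $X$ and $Y$, which gives item (1). For positive definite matrices, $\exp_I(X)=e^X$, and $\RR(X,Y)Z$ is a fixed non-zero multiple of $[[X,Y],Z]$. This gives item (2).

\subsection{Proof of Corollary \ref{c:random}}

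\begin{lemma}\label{l:generic}
Suppose that the sectional curvatures at $p$ are not all equal. Then every $(v_1,\dots,v_N)$ outside a closed null subset of $(T_p\M)^N$ satisfies the assumptions of Theorem \ref{t:smooth}, after reordering.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{l:generic}]
The polynomial map $(X,Y)\mapsto X\wedge Y\wedge\RR(X,Y)Y$, with values in $\Lambda^3T_p\M$, is not identically zero. Otherwise every non-zero $X\perp Y$ would be an eigenvector of $\RR_Y$. Then $\RR_Y$ would be scalar on $Y^\perp$, any two planes with a common line would have the same curvature, and hence all planes would.

So, outside a proper algebraic subset, every three of the $v_i$ span an affine plane whose direction is not invariant, and no four of them are coplanar. Any two dimensional face of the polytope then has the required properties.
\end{proof}

On a compact set of such tuples, $\epsilon_0$ in Theorem \ref{t:smooth} can be chosen uniformly. In normal coordinates divided by $\epsilon$, the normalized volume of the ball converges in total variation to normalized Lebesgue measure. Corollary \ref{c:random} follows.

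\section{Proof of Theorem \ref{t:analytic}}

Subsections \ref{s:prelim} and \ref{s:limit} apply to smooth metrics, and are used again in Section \ref{s:smooth}. The main implication is proved in Subsection \ref{s:23}.

\subsection{Preliminary calculations}\label{s:prelim}

For a convex set $\CC$ and $p\in\CC$, define the tangent cone and the normal cone by
\begin{equation}
K_p:=\overline{\{\tau\exp_p^{-1}q:\ q\in\CC,\ \tau\ge0\}},\qquad
N_p:=\{\xi\in T_p^*\M:\ \xi\le0\text{ on }K_p\}.
\end{equation}
The initial velocity of a smooth curve in $\CC$ starting at $p$ lies in $K_p$. If a smooth function $F$ has a local maximum on $\CC$ at $p$, then $dF(p)\in N_p$.

The next proposition is a form of the key lemma of \cite{LP22}, and we claim no novelty for it. We derive it by moving the center of the spheres, using \eqref{e:ledger} as in \cite[Section 6]{DGG26}.

\begin{proposition}\label{p:cone}
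Let $p$ be an interior point of a segment in a convex set $\CC$, and let $W$ be tangent to this segment at $p$. Then
\begin{equation}\label{e:cone}
e^{\tau\RR_W}K_p\subset K_p\qquad\text{for all }\tau\ge0.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{p:cone}]
We may assume $|W|=1$. Let $\gamma$ be the open segment, with $\gamma(0)=p$, and write $K(t)=K_{\gamma(t)}$. Take a small $\rho\ne0$ of either sign, and put $s=t-\rho$.

The map that sends $q$ to the midpoint of $[\gamma(s),q]$ sends $\CC$ into $\CC$. Its differential at $\gamma(t+\rho)$ therefore sends $K(t+\rho)$ into $K(t)$. This differential is $J(t+\rho)\mapsto J(t)$, where $J$ ranges over the Jacobi fields with $J(s)=0$. Such fields solve $J'=\sec(s,\cdot)J$. By \eqref{e:ledger}, the vector $V(t')=J(t')/(t'-s)$ solves
\begin{equation}
V'(t')=\Big(-\frac{t'-s}{3}R(t)+O(\rho^2)\Big)V(t')
\end{equation}
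between $t$ and $t+\rho$. Integrating, we obtain
\begin{equation}\label{e:step}
\Big(I+\frac{\rho^2}{2}R(t)+O(|\rho|^3)\Big)K(t+\rho)\subset K(t).
\end{equation}

Given $t_1\ne t_2$, apply \eqref{e:step} $k$ times with $\rho=(t_2-t_1)/k$. The product of the matrices is $I+O(1/k)$ and the cones are closed, so $K(t_2)\subset K(t_1)$. Hence $K(t)$ does not depend on $t$. For $\tau>0$, now take $t=0$ and $\rho^2=2\tau/k$ in \eqref{e:step}. The $k$-th power of the matrix preserves $K(0)$ and tends to $e^{\tau R(0)}$.
\end{proof}

The following lemma will allow us to ignore countably many extreme points.

\begin{lemma}\label{l:cut}
Let $A$ be finite, $\CC=\cconv A$ and $p\in\CC\setminus A$. Then $N_p$ has Lebesgue measure zero.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{l:cut}]
Otherwise the convex set $N_p$ has an interior point $\xi$, and $\xi(v)\le-c|v|$ on $K_p$ for some $c>0$. Put
\begin{equation}
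f(q)=\xi(\exp_p^{-1}q)+\dist(p,q)^2 .
\end{equation}
For small $\rho$, the open ball $B_\rho(p)$ misses $A$, the function $f$ is convex on it, and $f\le-\frac c2\dist(p,\cdot)$ on $\CC\cap B_\rho(p)$. Let $O=\{q\in B_\rho(p):f(q)>-c\rho/4\}$. Then $\CC\cap O\subset B_{\rho/2}(p)$.

Suppose that a segment with endpoints in $\CC\setminus O$ meets $O$. It then contains an arc with $f=-c\rho/4$ at both ends and $f>-c\rho/4$ inside, which contradicts the convexity of $f$. So $\CC\setminus O$ is closed and convex. It contains $A$ but not $p$, contrary to the definition of $\CC$.
\end{proof}

\subsection{The limit problem}\label{s:limit}

Let $D\subset\R^2$ be an open disc. Let $\bfQ=(\bfQ_{ab})$ be a smooth field of symmetric bilinear forms on $D$, with values in $\R^{n-2}$. The \underline{model connection} on $D\times\R^{n-2}$ has Christoffel symbols $\Gamma^z_{ab}=-\bfQ_{ab}(u)$, and all its other symbols vanish. Its geodesics solve
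\begin{equation}\label{e:model}
\ddot u=0,\qquad \ddot z=\bfQ_u(\dot u,\dot u).
\end{equation}
Define a vector-valued one-form on $D$ by
\begin{equation}\label{e:L}
\bfL(\partial_a):=\partial_y\bfQ_{xa}-\partial_x\bfQ_{ya}.
\end{equation}
The curvature of the model satisfies $\RR(\partial_x,\partial_y)\partial_a=(0,\bfL(\partial_a))$, and it vanishes if any argument is in a $z$ direction. So if $E$ and $W$ have $u$ components $e$ and $w$, then
\begin{equation}\label{e:modelR}
\RR_WE=\big(0,(e\wedge w)\bfL_u(w)\big),\qquad e^{\tau\RR_W}=I+\tau\RR_W .
\end{equation}
An orientation-preserving affine change of $u$ multiplies $\bfL$ by a positive constant.

Throughout this subsection, $A_j\subset\M$ are finite sets that shrink to a point, and each $\CC_j=\cconv A_j$ has at most countably many extreme points. We take normal coordinates centered at a point of $A_j$ and write them as
\begin{equation}\label{e:scale}
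(s_xx,\ s_yy,\ s_zz),
\end{equation}
where the positive factors $s_x,s_y,s_z$ tend to zero as $j\to\infty$. All objects are expressed in the rescaled coordinates $\bfx=(x,y,z)$. We fix a closed non-degenerate triangle $\Delta\subset D$ and a non-zero $\nu\in\R^{n-2}$, and make three assumptions.
\begin{enumerate}
\item[(H1)] The Christoffel symbols converge to those of the model in $C^\infty_{\rm loc}(D\times\R^{n-2})$.
\item[(H2)] Three points of $A_j$ converge to the vertices of $\Delta\times\{0\}$. The other points, if any, leave every bounded set.
\item[(H3)] For each $c>0$, the sets $\CC_j\cap\{\nu\cdot z\ge-c\}$ are uniformly bounded and accumulate only on $\Delta\times\R^{n-2}$.
\end{enumerate}
Write $Q=\nu\cdot\bfQ$, $L=\nu\cdot\bfL$ and $\Omega=\{u\in\operatorname{int}\Delta:L_u\ne0\}$. Each side of $\Delta$ has \underline{adapted coordinates}. These are the positively oriented affine coordinates in which the side is $[0,1]\times\{0\}$ and the third vertex is $(0,1)$.

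\begin{proposition}\label{p:limit}
Under these assumptions, the following hold.
\begin{enumerate}
\item[(1)] The integral curves of $\ker L$ in $\Omega$ are straight.
\item[(2)] Take adapted coordinates for a side. Suppose that $L=y^kL'$ near an interior point of this side, where $k\ge0$ is an integer and $L'$ is a smooth one-form. Then $L'(\partial_x)\ge0$ at this point.
\end{enumerate}
\end{proposition}

We begin by passing to the limit in the segments and in the sets.

\begin{claim}\label{c:geod}
If $\bfx_j\to\bfx$ and $\bfx_j'\to\bfx'$ in $D\times\R^{n-2}$, then the segments $[\bfx_j,\bfx_j']$, parametrized on $[0,1]$, converge in $C^1$ to the model geodesic from $\bfx$ to $\bfx'$.
\end{claim}

\begin{proof}[Proof of Claim \ref{c:geod}]
By \eqref{e:model}, this model geodesic exists and is unique. The differential of the model exponential map is block triangular with identity diagonal blocks. By (H1) and the inverse function theorem, there are geodesics from $\bfx_j$ to $\bfx_j'$ that converge in $C^1$ to the model one. Their lengths in $\M$ tend to zero, so they are minimizing for large $j$.
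\end{proof}

After passing to a subsequence, $\CC_j$ converges to a closed set $\CC_\infty$ in the sense of Kuratowski. That is, $\CC_\infty$ is both the set of limits and the set of accumulation points of sequences $\bfx_j\in\CC_j$. By (H3) it lies over $\Delta$, and its intersection with each half-space $\{\nu\cdot z\ge-c\}$ is compact. By Claim \ref{c:geod} it contains the model geodesic between any two of its points, so by (H2) it projects onto $\Delta$. The function
\begin{equation}
h(u):=\max\{\nu\cdot z:\ (u,z)\in\CC_\infty\}
\end{equation}
is therefore finite and upper semicontinuous on $\Delta$.

On any straight segment in $\Delta$, the function $h$ lies above the solution of $\ddot\zeta=Q(\dot u,\dot u)$ with the same endpoint values. This has two consequences. First, $h-\frac\Lambda2|u|^2$ is concave for $\Lambda=1+\sup_\Delta\|Q\|$. So $h$ is locally Lipschitz in $\operatorname{int}\Delta$. It is also continuous on $\Delta$, because a finite concave function on a simplex is lower semicontinuous \cite[Theorem 10.2]{Roc70}. Second,
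\begin{equation}\label{e:mu}
\mu:=Q-D^2h
\end{equation}
is a positive semidefinite matrix of Radon measures on $\operatorname{int}\Delta$.

The next lemma is the only place where the assumption on extreme points is used. It is modeled on the description of Euclidean convex envelopes as viscosity solutions, due to Oberman \cite{Obe07}. The additional information here is the constraint $L(w)=0$.

\begin{lemma}\label{l:touch}
Let $\varphi$ be smooth near $u_*\in\Delta$, and suppose that $h-\varphi$ has a local maximum on $\Delta$ at $u_*$. If $u_*$ is a vertex, suppose also that $h(u_*)>0$. Then there is $w\ne0$ with
\begin{equation}\label{e:touch}
D^2\varphi_{u_*}(w,w)\ge Q_{u_*}(w,w).
\end{equation}
If $u_*\in\operatorname{int}\Delta$, then $w$ can be chosen so that also $L_{u_*}(w)=0$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{l:touch}]
Adding $|u-u_*|^4$ to $\varphi$, we may assume that the maximum is strict on $\Delta\cap\{|u-u_*|\le\rho\}$, with $\rho$ small. Fix $c>|h(u_*)|$ and put
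\begin{equation}
Z=\{|u-u_*|\le\rho,\ \nu\cdot z\ge-c\},\qquad
F_\kappa(u,z)=\nu\cdot z-\varphi(u)+\kappa|z|^2 .
\end{equation}
The maximizers of $F_0$ on the compact set $\CC_\infty\cap Z$ have $u=u_*$ and $\nu\cdot z=h(u_*)$. They are interior to $Z$ and are not vertices of $\Delta\times\{0\}$. The maximizers of $F_\kappa$ have the same two properties when $\kappa>0$ is small. Fix such a $\kappa$.

By Lemma \ref{l:cut} and countability, there are linear functions $\lambda_j\to0$ such that $d(F_\kappa+\lambda_j)$ is not in the normal cone of $\CC_j$ at any extreme point in $Z\setminus A_j$. Let $\bfx_j$ maximize $F_\kappa+\lambda_j$ on $\CC_j\cap Z$. Along a subsequence, $\bfx_j$ tends to a maximizer $(u_\kappa,z_\kappa)$ of $F_\kappa$ on $\CC_\infty\cap Z$. For large $j$, the point $\bfx_j$ is a local maximum on $\CC_j$, and by (H2) it is not in $A_j$. By the choice of $\lambda_j$, it is not extreme.

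Let $W_j$ be tangent to a segment in $\CC_j$ that has $\bfx_j$ in its interior, with Euclidean length one in the rescaled coordinates. We may assume $W_j\to W=(w,\dot z)$. The second derivative of $F_\kappa+\lambda_j$ along the segment is non-positive at $\bfx_j$. By (H1) and \eqref{e:model}, at $u_\kappa$ we get
\begin{equation}\label{e:hess}
(Q-D^2\varphi)(w,w)+2\kappa\, z_\kappa\cdot\bfQ(w,w)+2\kappa|\dot z|^2\le0 .
\end{equation}
Since $W\ne0$, this forces $w\ne0$. For $w_\kappa=w/|w|$ it gives
\begin{equation}\label{e:hess2}
(Q-D^2\varphi)_{u_\kappa}(w_\kappa,w_\kappa)\le C\kappa,
\end{equation}
with $C$ independent of $\kappa$.

Now let $u_*$ be an interior point, so that $u_\kappa$ is one too for small $\kappa$. Let $v$ be a vertex of $\Delta$. Let $E_j\in K_{\bfx_j}$ be the initial velocity of the segment from $\bfx_j$ to the corresponding point of $A_j$. By Claim \ref{c:geod}, $E_j$ tends to a vector $E$ with $u$ component $v-u_\kappa$. Proposition \ref{p:cone} gives
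\begin{equation}
d(F_\kappa+\lambda_j)\big(e^{\tau\RR_{W_j}}E_j\big)\le0\qquad\text{for all }\tau\ge0.
\end{equation}
Let $j\to\infty$, use \eqref{e:modelR}, and then let $\tau\to\infty$. We obtain
\begin{equation}
\big((v-u_\kappa)\wedge w_\kappa\big)\,(\nu+2\kappa z_\kappa)\cdot\bfL_{u_\kappa}(w_\kappa)\le0 .
\end{equation}
The first factor takes both signs as $v$ ranges over the three vertices. Hence
\begin{equation}\label{e:kernel}
(\nu+2\kappa z_\kappa)\cdot\bfL_{u_\kappa}(w_\kappa)=0.
\end{equation}
As $\kappa\to0$, we have $u_\kappa\to u_*$, and $z_\kappa$ stays bounded. By \eqref{e:hess2} and \eqref{e:kernel}, any limit of the unit vectors $w_\kappa$ has the required properties.
\end{proof}

We next convert this pointwise information into an identity for the measure $\mu$. This is an instance of the passage from viscosity solutions to distributions studied by Ishii \cite{Ish95}. We give a direct proof, using the regularization of Lasry and Lions \cite{LL86}.

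\begin{lemma}\label{l:null}
Let $w$ be a smooth unit vector field that spans $\ker L$ on $\Omega$. Then $\mu w=0$ on $\Omega$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{l:null}]
For small $\kappa>0$ put
\begin{equation}
h^\kappa(u)=\max_{v\in\Delta}\Big(h(v)-\frac{|u-v|^2}{2\kappa}\Big).
\end{equation}
The function $h^\kappa+|u|^2/(2\kappa)$ is convex. If $\kappa^{-1}\ge2\Lambda$, then $h(v)-|u-v|^2/(2\kappa)-\Lambda|u|^2$ is concave in $(u,v)$, so $h^\kappa-\Lambda|u|^2$ is concave. Thus $h^\kappa\in C^{1,1}$ and
\begin{equation}
0\le H:=2\Lambda I-D^2h^\kappa\le 2\kappa^{-1}I .
\end{equation}

Let $u$ range over a compact subset of $\Omega$, and let $v$ be a maximizer. Boundedness of $h$ gives $|u-v|=O(\sqrt\kappa)$, and the local Lipschitz bound improves this to $O(\kappa)$. In particular $v\in\Omega$. For small $e$ we have
\begin{equation}
h(v+e)\le h^\kappa(u+e)+\frac{|u-v|^2}{2\kappa},
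\end{equation}
with equality at $e=0$. Suppose that $h^\kappa$ is twice differentiable at $u$. Apply Lemma \ref{l:touch} at $v$ to the second order Taylor polynomial of the right side, plus an arbitrarily small multiple of $|e|^2$. This gives
\begin{equation}
H_u(w(v),w(v))\le2\Lambda-Q_v(w(v),w(v))\le3\Lambda .
\end{equation}
Since $|w(u)-w(v)|=O(\kappa)$, the triangle inequality for the seminorm defined by $H_u$ yields
\begin{equation}
H_u(w(u),w(u))^{1/2}\le H_u(w(v),w(v))^{1/2}+O(\sqrt\kappa).
\end{equation}
Therefore $D^2h^\kappa(w,w)\ge Q(w,w)-O(\sqrt\kappa)$ almost everywhere on the compact set. As $h^\kappa\to h$ locally uniformly, $\mu(w,w)\le0$ in the sense of distributions. Since $\mu$ is positive semidefinite, $\mu w=0$.
\end{proof}

\begin{lemma}\label{l:edge}
In adapted coordinates for a side, $\partial_x^2h(x,0)=Q_{xx}(x,0)$ for $0<x<1$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{l:edge}]
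Let $h_0''=Q_{xx}(\cdot,0)$ and $h_0(0)=h_0(1)=0$. The set $\CC_\infty$ contains the model geodesic between the two vertices, so $h(x,0)\ge h_0(x)$.

For the reverse inequality, fix $\kappa>0$ and consider
\begin{equation}
\varphi(x,y)=h_0(x)+\kappa x(1-x)+C_1\sqrt{y+\rho},\qquad 0<\rho<1 .
\end{equation}
Then
\begin{equation}
D^2\varphi-Q=
\begin{bmatrix}
-2\kappa+O(y)&O(1)\\
O(1)&-\frac{C_1}{4}(y+\rho)^{-3/2}+O(1)
\end{bmatrix}.
\end{equation}
Choose first $y_0>0$ small and then $C_1$ large, both independent of $\rho$. We can arrange that this matrix is negative definite on $\Delta\cap\{y\le y_0\}$, and that $\varphi>h$ on $\Delta\cap\{y\ge y_0\}$.

A positive maximum of $h-\varphi$ on $\Delta$ would be attained in $\{y<y_0\}$. If it were attained at a vertex, then $h>\varphi>0$ there. So Lemma \ref{l:touch} would apply, and \eqref{e:touch} would contradict negative definiteness. Hence $h\le\varphi$. Put $y=0$, let $\rho\to0$, and then let $\kappa\to0$.
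\end{proof}

\begin{proof}[Proof of Proposition \ref{p:limit}]
Near a point of $\Omega$, take affine coordinates in which $\ker L$ is spanned by $\alpha\partial_x+\partial_y$, with $\alpha$ smooth. Put $\ell=L(\partial_x)$. Then $\ell\ne0$ and $L(\partial_y)=-\alpha\ell$. Put $m=\mu_{xx}\ge0$. Lemma \ref{l:null} says that
\begin{equation}
\mu_{xy}=-\alpha m,\qquad \mu_{yy}=\alpha^2m .
\end{equation}
By \eqref{e:L} and \eqref{e:mu}, we have $L(\partial_a)=\partial_y\mu_{xa}-\partial_x\mu_{ya}$ in the sense of distributions. For $a=x$ this is the transport equation
\begin{equation}\label{e:transport}
\partial_ym+\partial_x(\alpha m)=\ell .
\end{equation}
For $a=y$ it reads $\partial_y(\alpha m)+\partial_x(\alpha^2m)=\alpha\ell$. Subtracting $\alpha$ times \eqref{e:transport}, we get
\begin{equation}
(\partial_y\alpha+\alpha\partial_x\alpha)\,m=0 .
\end{equation}
By \eqref{e:transport}, $m$ does not vanish on any open set. So $\partial_y\alpha+\alpha\partial_x\alpha=0$. The slope $\alpha$ is thus constant along the integral curves, which is item (1).

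For item (2), suppose that $L'(\partial_x)<0$ at $(x_0,0)$. Near this point, $\alpha=-L'(\partial_y)/L'(\partial_x)$ is smooth up to and across the side. For $y>0$ we have $\ell<0$ there, so \eqref{e:transport} holds.

Let $\psi\ge0$ solve $\partial_y\psi+\alpha\partial_x\psi=0$ for $0\le y\le y_1$, where $\psi(\cdot,0)$ is a non-zero smooth bump function supported close to $x_0$. For small $y_1$, the support of $\psi$ stays in this neighborhood and in $\Delta$. Define
\begin{equation}
G(y)=\int\big(Q_{xx}\psi-h\,\partial_x^2\psi\big)\,dx .
\end{equation}
This function is continuous on $[0,y_1]$, and $G(0)=0$ by Lemma \ref{l:edge}. For $\chi\in C_c^\infty((0,y_1))$ we have $\int G\chi\,dy=\int\psi\chi\,dm$. Hence $G\ge0$. By \eqref{e:transport},
\begin{equation}
-\int G\chi'\,dy=-\int(\partial_y+\alpha\partial_x)(\psi\chi)\,dm=\iint\ell\psi\chi\,dx\,dy .
\end{equation}
So $G'(y)=\int\ell\psi\,dx<0$ on $(0,y_1)$. This contradicts $G(0)=0$ and $G\ge0$.
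\end{proof}

\subsection{Item (2) implies item (3)}\label{s:23}

Suppose that the implication fails in every neighborhood of a point $o$. Then there are triples $A_j=\{p_j,q_j,r_j\}$ tending to $o$ that satisfy item (2), and whose planes $\sigma_j\subset T_{p_j}\M$ are not geodesic. We may assume $\dist(p_j,q_j)\ge\dist(p_j,r_j)$. Choose an orthonormal frame $\mathfrak f_j$ at $p_j$ such that, in the associated normal coordinates,
\begin{equation}
q_j=(\epsilon_j,0,0),\qquad r_j=(\theta_j\epsilon_j,\eta_j,0),\qquad |\theta_j|\le1,\quad 0<\eta_j\le\epsilon_j .
\end{equation}
We may assume $\mathfrak f_j\to\mathfrak f$ and $\theta_j\to\theta$. In \eqref{e:scale} we take $s_x=\epsilon_j$ and $s_y=\eta_j$. Let $\Delta$ have vertices $(0,0)$, $(1,0)$, $(\theta,1)$, and let $D=\{|u|<2\}$. Then (H2) holds.

\medskip
\noindent\emph{Step 1: The vertical scale.} Let $\Gamma$ denote the Christoffel symbols in the normal coordinates of a frame $\mathfrak f'$, before rescaling. For $\omega=(\mathfrak f',s_x,s_y)$ put
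\begin{equation}
\bfF_{ab}(\omega;u)=-s_as_b\,\Gamma^z_{ab}(s_xx,s_yy,0),\qquad
\bfF(\omega;u)=\sum_\beta c_\beta(\omega)u^\beta .
\end{equation}
Here $\mathfrak f'$ ranges over the orthonormal frame bundle, so its base point varies too. The parameters $\omega_j=(\mathfrak f_j,\epsilon_j,\eta_j)$ tend to $\omega_\infty=(\mathfrak f,0,0)$. By analyticity, $\bfF$ extends to a bounded holomorphic function on $\mathcal U\times\{|x|,|y|<5\}$, for a small complex neighborhood $\mathcal U$ of $\omega_\infty$. Hence $|c_\beta|\le C4^{-|\beta|}$ on $\mathcal U$.

We normalize this family by its ideal of Taylor coefficients, a device that goes back to Bautin; see Fran\c{c}oise and Yomdin \cite{FY97}. The ring of holomorphic germs at $\omega_\infty$ is Noetherian. So the ideal generated by the components of all $c_\beta$ is generated by those with $|\beta|\le k_0$, for some $k_0$. Call these generators $g_1,\dots,g_d$.

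We use Cartan's theorem on division with bounds \cite[Section II.D]{GR65}. It gives a neighborhood $\mathcal U'$ of $\omega_\infty$ and a constant $C$ with the following property. Every bounded holomorphic $f$ on $\mathcal U$ whose germ lies in the ideal can be written on $\mathcal U'$ as $\sum f_ig_i$, with $\sup_{\mathcal U'}|f_i|\le C\sup_{\mathcal U}|f|$. Consequently, for large $j$ and all $\beta$,
\begin{equation}\label{e:bautin}
|c_\beta(\omega_j)|\le C4^{-|\beta|}\delta_j,\qquad\text{where }\ \delta_j:=\sum_{|\beta|\le k_0}|c_\beta(\omega_j)| .
\end{equation}

If $\delta_j=0$, then $\Gamma^z_{ab}$ vanishes on $\{z=0\}$ near the origin, and $\sigma_j$ is geodesic. So $\delta_j>0$. The first coordinate axis is a geodesic, so all $\Gamma^i_{xx}$ vanish on it. Hence $\bfF=0$ when $s_y=0$, and
\begin{equation}\label{e:order}
0<\delta_j\le C\eta_j\le C\epsilon_j .
\end{equation}
We take $s_z=\delta_j$. By \eqref{e:bautin}, a subsequence of $\bfF(\omega_j;\cdot)/\delta_j$ converges uniformly on the complex polydisc of radius $3$. The limit $\bfQ$ is analytic. It is not zero, since the norms of its coefficients with $|\beta|\le k_0$ add up to one.

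\medskip
\noindent\emph{Step 2: Verification of (H1).} The rescaled symbols are
\begin{equation}\label{e:rescaled}
\frac{s_ks_l}{s_i}\,\Gamma^i_{kl}(\epsilon_jx,\eta_jy,\delta_jz).
\end{equation}
By \eqref{e:order}, the prefactor is $O(\epsilon_j)$ except for $\Gamma^y_{xx}$ and $\Gamma^z_{ab}$. Since $\Gamma^y_{xx}$ vanishes on the first axis, its rescaled version is $\epsilon_j^2\eta_j^{-1}O(\eta_j+\delta_j)=O(\epsilon_j^2)$. For $\Gamma^z_{ab}$, replacing $\delta_jz$ by $0$ changes \eqref{e:rescaled} by $O(\epsilon_j^2)$ and leaves $-\bfF_{ab}(\omega_j;u)/\delta_j$. These estimates hold with any number of derivatives on compact sets. This proves (H1).

\medskip
\noindent\emph{Step 3: Verification of (H3), for every $\nu$.} Let
\begin{equation}
\Phi(u,z)=C_1|u|^2+\sqrt{1+|z|^2},\qquad 2C_1>\sup_D\|\bfQ\| .
\end{equation}
By \eqref{e:model}, the Hessian of $\Phi$ for the model connection is positive definite. The set $Z=\{\Phi\le3C_1+1\}$ is compact in $D\times\R^{n-2}$, is convex for the model, and contains $A_j$. Fix a compact neighborhood $Z'$ of $Z$ in $D\times\R^{n-2}$. For large $j$, all segments with endpoints in $Z$ stay in $Z'$, by Claim \ref{c:geod} and compactness. By (H1), $\Phi$ is convex along them, so they stay in $Z$. Hence $\CC_j\subset Z$.

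Let $\lambda$ be an affine function of $u$ with $\lambda\le0$ on $\Delta$, and let $\kappa>0$. For large $j$, the function $\lambda+\kappa\Phi$ is convex on $Z$, so its maximum on $\CC_j$ is attained on $A_j$. Letting $j\to\infty$ and then $\kappa\to0$, we find $\lambda\le0$ at all accumulation points of $\CC_j$. This proves (H3).

\medskip
\noindent\emph{Step 4: The contradiction.} Choose $\nu$ with $Q=\nu\cdot\bfQ\not\equiv0$. We first check that $L\not\equiv0$. Otherwise, two applications of the Poincar\'e lemma give $Q=D^2\varphi$ on $D$, with $\varphi(0)=0$ and $d\varphi(0)=0$. Rays through the origin of normal coordinates are geodesics, so $Q_u(u,u)=0$. Then $\varphi$ is affine along every ray through the origin. This gives $\varphi\equiv0$, a contradiction.

For each side of $\Delta$, write $L=y^kL'$ in adapted coordinates, where $L'$ is analytic and does not vanish identically on the side. Let $\mathcal E$ consist of the three vertices and the zeros of the three forms $L'$ on their respective sides. This is a finite set.

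The set $\Omega$ is open and non-empty. Choose $u_0\in\Omega$ that lies on no line through two points of $\mathcal E$, and let $w$ span $\ker L_{u_0}$. By item (1) of Proposition \ref{p:limit},
\begin{equation}
L_{u_0+tw}(w)=0
\end{equation}
for small $t$. By analyticity, this holds along the whole chord of $\Delta$. One endpoint $u_1$ of the chord is not in $\mathcal E$, and is therefore interior to a side.

In the coordinates adapted to this side, we have $L'_{u_1}\ne0$ and $L'_{u_1}(w)=0$. Since $w$ is transverse to the side, $L'_{u_1}(\partial_x)\ne0$. But item (2) of Proposition \ref{p:limit} applies to both $\nu$ and $-\nu$, and gives $L'_{u_1}(\partial_x)=0$. This contradiction shows that item (2) implies item (3).

\subsection{The remaining implications}

Item (1) implies item (2) by \eqref{e:closed}. Item (4) implies item (1), since the union in item (4) is a continuous image of a square.

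Assume item (3). There is a small $\rho>0$, uniform for $p$ near $o$, such that $\exp_p(\sigma\cap B_{3\rho})$ is an embedded analytic disc. It is totally geodesic near $p$, and hence everywhere. We may assume that $U$ has diameter less than $\rho$, so that $q$ and $r$ lie in $S=\exp_p(\sigma\cap B_\rho)$.

Two points of $S$ are joined by a shortest path in the larger disc, of length less than $2\rho$. This path is a geodesic of $\M$, so it is the segment between them. It lies in $B_\rho(p)$, and thus in $S$. Therefore $S$ is convex, and we are in the classical two dimensional situation. A maximal geodesic of $S$ divides it into two convex parts, because a segment can cross it at most once. The union in item (4) is the intersection of three such closed parts, one for each side. It is convex, contains $p,q,r$, and is contained in their hull. This is item (4), and the proof of Theorem \ref{t:analytic} is complete.

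\section{Proof of Theorem \ref{t:smooth}}\label{s:smooth}

By \eqref{e:closed}, it suffices to prove the statement about extreme points. Suppose that it fails. Then there are $\epsilon_j\to0$ and $v_i^j\to v_i$ such that, with
\begin{equation}
q_i^j=\exp_p(\epsilon_jv_i^j),\qquad A_j=\{q_1^j,\dots,q_N^j\},
\end{equation}
each $\CC_j=\cconv A_j$ has at most countably many extreme points.

Take normal coordinates at $q_1^j$ in which $q_2^j$ and $q_3^j$ lie in the plane of the first two axes. We may assume that the frames converge to a frame at $p$. Its first two vectors $X,Y$ span the non-invariant plane $\sigma=\operatorname{span}\{v_2-v_1,v_3-v_1\}$. In \eqref{e:scale} we take
\begin{equation}
s_x=s_y=\epsilon_j,\qquad s_z=\epsilon_j^3 .
\end{equation}
We also use the isotropic coordinates $(u,z')$, where $z'=\epsilon_j^2z$. In these, $q_i^j$ tends to $v_i-v_1$. Let $\Delta_j\subset\R^2$ be the Euclidean triangle spanned by the first three points. Let $\Delta$ be its limit, and let $D$ be any open disc containing $\Delta$.

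In \eqref{e:rescaled}, with the present scale factors, all prefactors are $O(\epsilon_j)$ except that of $\Gamma^z_{ab}$. Christoffel symbols in normal coordinates vanish at the origin. So $\epsilon_j^{-1}\Gamma^z_{ab}(\epsilon_ju,\epsilon_j^3z)$ converges to a linear function of $u$, and (H1) holds. The $z$ components of $\RR(\partial_x,\partial_y)\partial_a$ are rescaled by the factor $s_xs_ys_a/s_z=1$. Therefore
\begin{equation}\label{e:Lconst}
\bfL_u(w)=\big(\RR_p(X,Y)w\big)^\perp,
\end{equation}
where we identify $\R^2$ with $\sigma$, and $\perp$ is the projection to $\sigma^\perp$. This form does not depend on $u$. It is not zero, because $\sigma$ is not invariant.

The triangle is a face of the polytope and contains no other $v_i$. So the set of $\nu\in\sigma^\perp$ with $\nu\cdot(v_i-v_1)<0$ for all $i>3$ is open and non-empty. Choose $\nu$ in this set with $L=\nu\cdot\bfL\ne0$. For $i>3$, the $z$ coordinate of $q_i^j$ has size comparable to $\epsilon_j^{-2}$. This gives (H2).

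We turn to (H3). In the coordinates $(u,z')$, the Christoffel symbols are $O(\epsilon_j^2)$ on a fixed ball about the origin that contains $\CC_j$. So for every linear function $\lambda$ of norm one, the function $\lambda+C\epsilon_j^2|(u,z')|^2$ is geodesically convex on this ball. Hence $\max_{\CC_j}\lambda\le\max_{A_j}\lambda+C\epsilon_j^2$. It follows that $\CC_j$ lies within distance $C\epsilon_j^2$ of the Euclidean hull of $A_j$.

For large $j$, the inequality
\begin{equation}
|z'|+\dist(u,\Delta_j)+C_1\,\nu\cdot z'\le0
\end{equation}
holds on $A_j$, with a fixed $C_1>0$. Its left side is convex and Lipschitz in the Euclidean sense, so it is at most $C\epsilon_j^2$ on $\CC_j$. Dividing by $\epsilon_j^2$, we get
\begin{equation}
|z|+\epsilon_j^{-2}\dist(u,\Delta_j)\le C-C_1\,\nu\cdot z\qquad\text{on }\CC_j .
\end{equation}
This proves (H3).

Let $e_1,e_2,e_3$ be the side vectors of $\Delta$, oriented counterclockwise. Apply item (2) of Proposition \ref{p:limit} with $k=0$ to each side. We obtain
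\begin{equation}
L(e_1)\ge0,\qquad L(e_2)\ge0,\qquad L(e_3)\ge0 .
\end{equation}
The form $L$ is constant and $e_1+e_2+e_3=0$, so all three numbers vanish. Hence $L=0$, contrary to the choice of $\nu$. This proves Theorem \ref{t:smooth}.

\section{Proof of Theorem \ref{t:main}}

A manifold of constant curvature has local charts in which geodesics are straight lines: Euclidean coordinates, central projection of the sphere, or the Klein model. In such a chart, the hull of a small finite set is a Euclidean polytope. So item (1) implies item (2). Item (2) clearly implies item (3).

Suppose that item (1) fails. Since $\M$ is connected and $n\ge3$, Schur's lemma gives a point $p$ at which the sectional curvatures are not all equal. By Lemma \ref{l:generic}, some $v_1,\dots,v_N\in T_p\M$ satisfy the assumptions of Theorem \ref{t:smooth}. For every neighborhood $U$ of $p$, that theorem then provides a non-empty open set of tuples in $U^N$ whose hulls are not closed. So item (3) fails.

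The assumption of Conjecture \ref{conj} implies item (2) with $N=3$, and the conjecture follows.

\end{document}
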